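\documentclass{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\ra}{\rightarrow}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\oT}{\overline{T}}
\newcommand{\uT}{\underline{T}}
\newcommand{\TV}{\textnormal{\tiny TV}}
\newcommand{\LS}{\textnormal{\tiny LS}}

\begin{document}

\title{Cutoffs for local chains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Markov chains whose coordinates interact with their neighbors and show that two features of product chains survive the interaction. First, whenever a translation invariant, finite range dynamics on $\Z^d$ mixes in the box of side $n$ in time $n^{o(1)}$, it has a total variation cutoff in that box at almost every scale. Reversibility, monotonicity, curvature and a spectral gap play no role, and the exceptional scales cannot be removed. Second, for reversible local chains on finite graphs of polynomial growth, the inverse logarithmic Sobolev constant is at most a power of the total variation mixing time, up to one logarithmic factor. Rapid mixing is therefore independent of the distance and stable under a change of the rates. The examples include the supercritical contact process and the planar Ising model at all low temperatures.
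\end{abstract}

\maketitle

\section{Introduction}

Let $S$ be a standard Borel space, $\Lambda_n=[-n,n]^d\cap\Z^d$, $\rho\ge1$ an integer and $K$ a Markov kernel on $S^{\Lambda_\rho}$. Attach to each site $v\in\Z^d$ a Poisson clock of rate $1$ and, when it rings, update the spins in $v+\Lambda_\rho$ according to $K$. We call the resulting process on $S^{\Z^d}$ a \emph{local chain} and denote its semigroup by $H_t$. Up to a linear change of time, every translation invariant particle system with finite range and bounded rates has this form. If $K$ reads and changes only the spin at the origin, the process is a product chain with identical coordinates.

Let $\pi$ be a probability on $S^{\Z^d}$. Let $\mathcal{M}$ be either a singleton $\{\nu\}$, where the spins are i.i.d.\ under $\nu$, or the set of all point masses. The first choice includes the constant configurations and the second gives the worst case. Write $\|\cdot\|_\Lambda$ for the total variation between the marginals on $\Lambda$ and set
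\[
 d_n(t):=\sup_{\nu\in\mathcal{M}}\|\nu H_t-\pi\|_{\Lambda_n}.
\]
This distance is nondecreasing in $n$ but need not be monotone in $t$. For $\epsilon\in(0,1/4]$, we therefore use two mixing times,
\[
 \uT_n(\epsilon):=\inf\{t\ge0\,|\,d_n(t)<1-\epsilon\},\quad
 \oT_n(\epsilon):=\sup\{t\ge0\,|\,d_n(t)>\epsilon\},
\]
where $\sup\emptyset:=0$, and we put $t_n:=\oT_n(1/4)$. The chain has a \emph{cutoff along} an infinite set $\mathcal{N}\subset\mathbb{N}$ if $\oT_n(\epsilon)/\uT_n(\epsilon)\ra1$ along $\mathcal{N}$ for every $\epsilon$. In that case, along $\mathcal{N}$,
\[
 d_n(at_n)\ra1\quad\forall a\in(0,1),\qquad d_n(at_n)\ra0\quad\forall a>1.
\]

Cutoff is widely expected for high dimensional chains that mix quickly; see \cite{D96,LP17,S25} for surveys. Product chains are the model case. They are treated by Barrera, Lachaud and Ycart \cite{BLY06} and, through the Hellinger distance, by Chen and Kumagai \cite{CK18}, while Lacoin \cite{L15} shows that even a product chain can fail to have a cutoff. For interacting chains, Lubetzky and Sly \cite{LS13,LS14} prove cutoff on lattices for monotone systems under strong spatial mixing and for general spin systems at high temperature. Salez \cite{S24} and Pedrotti and Salez \cite{PS26} derive cutoff from curvature or from a Poincar\'e inequality out of equilibrium.

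Our first theorem needs only a rough upper bound on the mixing time. Set $I_j=\{n\in\mathbb{N}\,|\,2^j\le n<2^{j+1}\}$. We say that $\mathcal{N}$ \emph{contains almost every scale} if $\{j\,|\,I_j\subset\mathcal{N}\}$ has natural density one.

\begin{thm}\label{t-main}
Consider a local chain on $\Z^d$ satisfying
\begin{equation}\label{eq-ass}
 d_n(0)>0\ \text{ for some }n,\qquad \oT_n(\epsilon)=o(n)\quad\forall\epsilon\in(0,1/4].
\end{equation}
For every $\epsilon\in(0,1/4]$, there is an integer $L$, depending only on $\epsilon$, such that
\begin{equation}\label{eq-sandwich}
 0<t_{\lfloor n/L\rfloor}\le\uT_n(\epsilon)\le\oT_n(\epsilon)\le t_{Ln}
\end{equation}
for $n$ large enough. Moreover:
\begin{itemize}
\item[(1)] If $t_n\le n^{o(1)}$, then there is a cutoff along a set containing almost every scale.
\item[(2)] If $t_n=O(\log n)$, then the window is bounded on average, in the sense that
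\[
 \sup_{J\ge1}\frac1J\sum_{j=1}^J\max_{n\in I_j}\left(\oT_n(\epsilon)-\uT_n(\epsilon)\right)<\infty,\quad\forall\epsilon\in(0,1/4].
\]
\item[(3)] If $t_{2n}\sim t_n$, then there is a cutoff along $\mathbb{N}$.
\end{itemize}
\end{thm}

The chain is not required to be ergodic, so the theorem applies inside a phase. To our knowledge, part (1) of the next corollary is the first cutoff result for the planar Ising model that covers the whole low temperature regime.

\begin{cor}\label{c-ex}
Each of the following has a cutoff along a set containing almost every scale.
\begin{itemize}
\item[(1)] The heat-bath dynamics of the Ising model on $\Z^2$ at any $\beta>\beta_c$, started from the all-plus configuration, with $\pi$ the plus state.
\item[(2)] The contact process on $\Z^d$ with any infection rate $\lambda>\lambda_c$, started from the fully occupied configuration, with $\pi$ the upper invariant measure. Here the window is bounded on average.
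\end{itemize}
\end{cor}

In the generality of Theorem \ref{t-main}, one cannot ask for all scales.

\begin{prop}\label{p-sharp}
There is a product chain with $S$ countable and $\mathcal{M}=\{\nu\}$ that satisfies \textnormal{(\ref{eq-ass})} and $t_n=O(\log n)$ but has no cutoff along $\mathbb{N}$.
\end{prop}

Next, we turn to finite chains, for which no homogeneity is assumed. Let $V$ be the vertex set of a graph with $N\ge2$ vertices, $B(v,r)$ its balls and $\mathsf{V}(r)=\max_v|B(v,r)|$. Let $S$ be finite and $\pi$ be a positive probability on a set $\Omega\subset S^V$. A stochastic matrix on $\Omega$ is \emph{local at $v$} if it changes only the spins in $B(v,\rho)$ and the law of their new values depends only on their old values. For $v\in V$, let $K_v$ be local at $v$ and reversible with respect to $\pi$, with all nonzero entries at least $p$. Set
\[
 H_t=\exp\Big\{t\sum_{v\in V}(K_v-I)\Big\},\quad
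 \cE_v(g)=\langle g,(I-K_v)g\rangle_\pi,\quad\cE=\sum_{v\in V}\cE_v.
\]
This covers the Glauber dynamics with soft or hard constraints, block dynamics and kinetically constrained models. With $\Ent_\pi(f)=\pi(f\log f)-\pi(f)\log\pi(f)$, define
\[
 T_{\TV}=\inf\Big\{t\ge0\,\Big|\max_x\|H_t(x,\cdot)-\pi\|_{\TV}\le\frac18\Big\},\quad
 T_{\LS}=\sup_{g\text{ nonconstant}}\frac{\Ent_\pi(g^2)}{\cE(g)}.
\]

A logarithmic Sobolev inequality implies rapid mixing \cite{DSC96}. The general converse loses a factor $\log(1/\pi_*)$, where $\pi_*=\min_x\pi(x)$, and this is typically of order $N$. For product chains, tensorization reduces the loss to the size of one coordinate. The next theorem reduces it, for any local chain, to a power of $T_{\TV}$ times the volume of a ball of radius about $T_{\TV}$. It also covers prescribed orders of updates. A \emph{circuit of depth $T$} is a product $K_{v_1}\cdots K_{v_M}$ whose factors split into $T$ consecutive layers, such that the balls $B(v_i,\rho)$ within a layer are disjoint.

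\begin{thm}\label{t-ls}
In the above setting:
\begin{itemize}
\item[(1)] If $T_{\TV}<\infty$, then, with $\tau=16T_{\TV}+1$ and $D=\mathsf{V}(2\rho)$,
\[
 T_{\LS}\le2\Big(2+\log\frac{16N}{p}\Big)\,\tau\,\big(2+\tau\mathsf{V}(15\rho D\tau)\big).
\]
\item[(2)] If the $K_v$ are positive semidefinite, as heat-bath updates are, and some circuit $Q$ of depth $T$ satisfies $\max_x\|Q(x,\cdot)-\pi\|_{\TV}\le1/4$, then
\[
 T_{\LS}\le16\Big(2+\log\frac1p\Big)T^2\,\mathsf{V}(2\rho T).
\]
\end{itemize}
\end{thm}

For a semigroup $H_t'$ that is reversible with respect to $\pi$, the \emph{uniform mixing time} is the first $t$ at which $\max_{x,y}|H'_t(x,y)/\pi(y)-1|\le1/2$.

\begin{cor}\label{c-robust}
Assume that $\mathsf{V}(r)\le A(1+r)^d$ for all $r$ and $\log(1/\pi_*)\le N^A$. There is $C=C(A,d,\rho,p)$ such that
\[
 T_{\LS}\le C(1+T_{\TV})^{d+2}\log N.
\]
Moreover, any $\pi$-reversible chain whose Dirichlet form $\cE'$ satisfies $\cE\le b\cE'$ has uniform mixing time at most $Cb(1+T_{\TV})^{d+2}\log^2N$.
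\end{cor}

Thus, for local chains on lattices, it is equivalent to bound $T_{\TV}$, $T_{\LS}$ or the uniform mixing time by a power of $\log N$. This property does not depend, for instance, on the choice between heat-bath and Metropolis rates. The classical equivalences of Stroock and Zegarlinski \cite{SZ92} and of Martinelli and Olivieri \cite{MO94} require estimates that are uniform in the volume and the boundary condition. The entropy inequalities that Blanca et al.\ \cite{BCC22} derive from contractive couplings likewise require all pinnings. Theorem \ref{t-ls} uses the mixing time of a single chain. For general graphs, the total variation mixing time is not stable under bounded changes of the rates; see Ding and Peres \cite{DP13}.

We should be explicit about what is not proved. Theorem \ref{t-main} concerns the law of the spins in a box of the infinite system. We do not know whether logarithmic mixing alone forces a cutoff for the entire configuration on a finite torus (see Remark \ref{r-torus}), nor whether exceptional scales can occur when $\mathcal{M}$ is the set of all point masses. Theorem \ref{t-ls} does not assert a cutoff.

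The article is organized as follows. Section \ref{s-comp} compares a local chain with a product of localized copies of itself. Section \ref{s-cutoff} uses this comparison to show that the mixing windows at different scales do not overlap, which gives Theorem \ref{t-main}. Section \ref{s-finite} contains the proofs of Theorem \ref{t-ls} and Corollary \ref{c-robust}, and Section \ref{s-ex} those of Corollary \ref{c-ex} and Proposition \ref{p-sharp}. Auxiliary facts are collected in the appendix.

Throughout, $a_n\sim b_n$ means $a_n/b_n\ra1$, and $a_n\le n^{o(1)}$ means that $a_n=O(n^\delta)$ for every $\delta>0$. Poisson and binomial variables are denoted by $\mathrm{Poi}(\cdot)$ and $\mathrm{Bin}(\cdot,\cdot)$.

\section{Comparison with product chains}\label{s-comp}

This section provides the two estimates behind Theorem \ref{t-main}. The first is a consequence of the product formula for the Hellinger distance.

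\begin{lem}{\rm(\cite[Proposition 2.2]{CK18})}\label{l-prod}
For probabilities $\alpha,\beta$ on a common measurable space and $m\ge1$,
\[
 \|\alpha^{\otimes m}-\beta^{\otimes m}\|_{\TV}\ge1-\left(1-\|\alpha-\beta\|_{\TV}^2\right)^{m/2}.
\]
\end{lem}

The second is the familiar bound on the speed of propagation. To realize a local chain $X$, give each ring of each clock an independent uniform mark, and let the new spins be a fixed measurable function of the old spins and the mark. The \emph{support} of a ring at $v$ is $v+\Lambda_\rho$. The chain \emph{localized to} $\Lambda$ is the process on $S^\Lambda$ that has the same initial spins and uses only the rings with support in $\Lambda$. Set $D_0=(4\rho+1)^d$ and $c_0=(2\rho e^2D_0)^{-1}$.

\begin{lem}\label{l-local}
Let $z\in\Z^d$, $n,R\ge1$ and $0\le t\le c_0R$. For any initial law, with probability at least $1-|\Lambda_{n+\rho}|e^{-R/(2\rho)}$, the chain $X$ and the chain localized to $z+\Lambda_{n+R}$ agree on $z+\Lambda_n$ at time $t$.
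\end{lem}

\begin{proof}
A \emph{path} of length $k$ is a sequence of $k$ rings at decreasing times in $[0,t]$, such that the first support meets $z+\Lambda_n$ and consecutive supports meet. The spins of $X_t$ in $z+\Lambda_n$ are obtained by applying, in chronological order, only the rings that lie on some path. The expected number of paths of length $k$ is at most
\[
 |\Lambda_{n+\rho}|\frac{(D_0t)^k}{k!}\le|\Lambda_{n+\rho}|\Big(\frac{eD_0t}{k}\Big)^k.
\]
For $k=\lfloor R/(2\rho)\rfloor+1$, we have $k\ge e^2D_0t$, so this is at most $|\Lambda_{n+\rho}|e^{-R/(2\rho)}$. The $i$th ring of a path has support in $z+\Lambda_{n+2\rho i}$. Hence, if there is no path of length $k$, every ring on a path is also used by the localized chain.
\end{proof}

\begin{rem}\label{r-torus}
Lemma \ref{l-local} also holds on the torus of side $2(n+R)+1$. Let $R=R_n$ satisfy $R_n/\log n\ra\infty$. Suppose that $d_n(c_0R_n)\ra0$ and that, at time $c_0R_n$, the chain on the torus is within $o(1)$ of its equilibrium. By the lemma, the two equilibria have marginals on $\Lambda_n$ within $o(1)$ of each other. The distance of the torus chain observed on $\Lambda_n$ is then $d_n(t)+o(1)$, uniformly for $t\le c_0R_n$. In this situation Theorem \ref{t-main} describes the torus with thin walls erased. What it does not control is information that can be read only by looking at the walls as well.
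\end{rem}

\section{Cutoffs for local chains}\label{s-cutoff}

The key point is that a box finishes mixing before a slightly larger box begins. Lower bounds through well separated boxes go back to \cite{LS13}. Here the boxes are macroscopic and their number is fixed.

\begin{prop}\label{p-key}
Assume \textnormal{(\ref{eq-ass})}, let $\epsilon\in(0,1/4]$, and set $m=\lceil8\epsilon^{-2}\log(4/\epsilon)\rceil$ and $L=5m$. Then, for $n$ large enough,
\[
 \oT_n(\epsilon)\le\uT_{Ln}(\epsilon).
\]
\end{prop}

\begin{proof}
Set $u=\oT_{Ln}(\epsilon/4)+1$ and $\eta_n=|\Lambda_{n+\rho}|e^{-n/(2\rho)}$. By (\ref{eq-ass}), for $n$ large enough,
\begin{equation}\label{eq-large}
 u+\oT_n(\epsilon)\le c_0n,\qquad 8m\eta_n\le\epsilon.
\end{equation}
Fix such an $n$. It suffices to show that, if $d_n(t)>\epsilon$, then $d_{Ln}(s)\ge1-\epsilon$ for all $s\in[0,t]$. Fix such $s$ and $t$, and put $t'=u+t-s$. By (\ref{eq-large}), each of $t$, $t'$ and $t-s$ is at most $c_0n$. Lemma \ref{l-local} therefore applies at these times with $R=n$ and error $\eta_n$.

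We first look at one box. Choose $\nu\in\mathcal{M}$ with $\|\nu H_t-\pi\|_{\Lambda_n}>\epsilon$. Start the chain localized to $\Lambda_{2n}$ from $\nu$, and let $\alpha$ and $\beta$ be the laws of its spins in $\Lambda_n$ at times $t$ and $t'$. Since $t'\ge u$, we have $d_n(t')\le d_{Ln}(t')\le\epsilon/4$. Thus
\[
 \|\alpha-\beta\|_{\TV}\ge\epsilon-\frac\epsilon4-2\eta_n\ge\frac\epsilon2.
\]
Lemma \ref{l-prod} and the choice of $m$ give
\begin{equation}\label{eq-far}
 \|\alpha^{\otimes m}-\beta^{\otimes m}\|_{\TV}\ge1-e^{-m\epsilon^2/8}\ge1-\frac\epsilon4.
\end{equation}

Next, let $z_i=(5n(i-1),0,\dots,0)$ for $1\le i\le m$. The boxes $z_i+\Lambda_{2n}$ are disjoint and contained in $\Lambda_{Ln}$. There is $\nu'\in\mathcal{M}$ whose restrictions to these boxes are independent translates of the restriction of $\nu$ to $\Lambda_{2n}$. Indeed, take $\nu'=\nu$ in the i.i.d.\ case and, in the case of point masses, copy the same pattern into each box. Under $\nu'$, the $m$ localized chains are independent and identically distributed up to translation. By Lemma \ref{l-local}, the marginals of $\nu'H_t$ and $\nu'H_{t'}$ on $W=\bigcup_i(z_i+\Lambda_n)$ are within $m\eta_n$ of $\alpha^{\otimes m}$ and $\beta^{\otimes m}$, respectively. Hence, by (\ref{eq-far}),
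\[
 \|\nu'H_t-\nu'H_{t'}\|_W\ge1-\frac\epsilon4-2m\eta_n.
\]

Finally, we go back in time by $t-s$. Let $\Phi$ be the Markov kernel that takes a configuration on $\Lambda_{Ln}$, runs the $m$ localized chains for time $t-s$ and returns the spins in $W$. By the Markov property and Lemma \ref{l-local}, $\Phi$ maps the marginals of $\nu'H_s$ and $\nu'H_u$ on $\Lambda_{Ln}$ to within $m\eta_n$ of the marginals of $\nu'H_t$ and $\nu'H_{t'}$ on $W$, respectively. As Markov kernels contract the total variation,
\[
 \|\nu'H_s-\nu'H_u\|_{\Lambda_{Ln}}\ge1-\frac\epsilon4-4m\eta_n\ge1-\frac{3\epsilon}4.
\]
Together with $d_{Ln}(u)\le\epsilon/4$, this yields $d_{Ln}(s)\ge1-\epsilon$.
\end{proof}

The rest of the proof telescopes the windows over the scales. This device is modeled on the argument of Dekking and Host \cite{DH91} for maxima of branching random walks, in the form used by Bolthausen, Deuschel and Zeitouni \cite{BDZ11} to obtain tightness along a dense subsequence.

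\begin{proof}[Proof of Theorem \ref{t-main}]
Both mixing times are nondecreasing in $n$, and the definitions give $\uT_n(\epsilon)\le t_n\le\oT_n(\epsilon)$. By Proposition \ref{p-key}, for $n$ large enough,
\[
 \oT_n(\epsilon)\le\uT_{Ln}(\epsilon)\le t_{Ln},\qquad
 \uT_n(\epsilon)\ge\uT_{L\lfloor n/L\rfloor}(\epsilon)\ge\oT_{\lfloor n/L\rfloor}(\epsilon)\ge t_{\lfloor n/L\rfloor}.
\]
To see the positivity in (\ref{eq-sandwich}), choose $n_0$ and $\epsilon_0\in(0,1/4]$ with $d_{n_0}(0)\ge2\epsilon_0$. The probability that a spin in $\Lambda_{n_0}$ is updated by time $t$ is at most $|\Lambda_{n_0+\rho}|t$. Hence $\oT_n(\epsilon_0)\ge\oT_{n_0}(\epsilon_0)>0$ for $n\ge n_0$. The first inequality in the display, applied with $\epsilon_0$, then shows that $t_n>0$ for large $n$. This proves (\ref{eq-sandwich}).

Write $s_j=t_{2^j}$ and choose $k=k(\epsilon)$ with $2^k\ge L$. There is $j_0$ such that
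\begin{equation}\label{eq-dyadic}
 0<s_{j-k}\le\uT_n(\epsilon)\le\oT_n(\epsilon)\le s_{j+k+1},\quad\forall n\in I_j,\ j\ge j_0.
\end{equation}

For (1), set $b_j=\log(s_{j+1}/s_j)$ when $s_j>0$ and $b_j=0$ otherwise. Then $b_j\ge0$ and, since $t_n\le n^{o(1)}$, the telescoping sum $\sum_{j\le J}b_j$ is $o(J)$. By Lemma \ref{l-density}, there is a set $\mathcal{J}$ of density one along which $b_{j+i}\ra0$ for every $i\in\Z$. This set does not depend on $\epsilon$. Along $\mathcal{J}$, we have $s_{j+k+1}/s_{j-k}\ra1$ for every $k$. By (\ref{eq-dyadic}), there is a cutoff along $\bigcup_{j\in\mathcal{J}}I_j$. Under the hypothesis of (3), $b_j\ra0$, so one may take $\mathcal{J}=\mathbb{N}$.

For (2), (\ref{eq-dyadic}) gives
\[
 \sum_{j=j_0}^J\max_{n\in I_j}\left(\oT_n(\epsilon)-\uT_n(\epsilon)\right)
 \le\sum_{j=j_0}^J(s_{j+k+1}-s_{j-k})\le(2k+1)s_{J+k+1}=O(J),
\]
and the terms with $j<j_0$ are finite.
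\end{proof}

\begin{rem}\label{r-count}
Fix $\epsilon$ and $\delta>0$, and call $j$ \emph{exceptional} if $\oT_n(\epsilon)>(1+\delta)\uT_n(\epsilon)$ for some $n\in I_j$. Summing logarithms in (\ref{eq-dyadic}) shows that the number of exceptional $j\le J$ is $O(\log(2+s_{J+k+1}))$. When $t_n=O(\log n)$, this is $O(\log J)$. The example in Subsection \ref{ss-sharp} attains this order.
\end{rem}

\begin{rem}
As $S$ is arbitrary, an i.i.d.\ random environment can be included among the spins as a component that is never updated. The case $\mathcal{M}=\{\nu\}$ of Theorem \ref{t-main} therefore covers disordered systems with bounded rates, for the distance between the joint laws of the environment and the spins in the box.
\end{rem}

\section{Mixing of finite local chains}\label{s-finite}

In this section, we work in the setting of Theorem \ref{t-ls}. The plan is to bound the entropy lost in each step by an energy, and then to show that the energy grows slowly along the chain.

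\subsection{Entropy and energy}

For a stochastic matrix $Q$ with $\pi Q=\pi$, set
\[
 \mathcal{D}_Q(h)=\sum_{x,y}\pi(x)Q(x,y)(h(x)-h(y))^2=2\langle h,(I-Q)h\rangle_\pi.
\]

\begin{lem}\label{l-step}
If $\pi Q=\pi$ and the nonzero entries of $Q$ are at least $q$, then
\[
 \Ent_\pi(f)-\Ent_\pi(Qf)\le\Big(2+\log\frac1q\Big)\mathcal{D}_Q(\sqrt f),\quad\forall f\ge0.
\]
\end{lem}

\begin{proof}
The left side equals $\sum_x\pi(x)\Ent_{Q(x,\cdot)}(f)$. Apply Lemma \ref{l-known}(1) to each $Q(x,\cdot)$, and bound the variance of $\sqrt f$ by its mean squared distance from $\sqrt{f(x)}$.
\end{proof}

Let $Q_0,\dots,Q_m$ be $\pi$-reversible and positive semidefinite stochastic matrices, with $Q_i$ local at $v_i$. The \emph{cone} $\mathcal{C}$ of the index $0$ consists of $0$ and of all $i$ for which there are indices $0=i_0<\dots<i_k=i$ such that the balls $B(v_{i_l},\rho)$ and $B(v_{i_{l+1}},\rho)$ meet for each $l<k$.

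\begin{lem}\label{l-cone}
Let $f=g^2$ and $h=\sqrt{Q_1\cdots Q_mf}$. Then
\[
 \mathcal{D}_{Q_0}(h)\le16\sum_{i\in\mathcal{C}}\langle g,(I-Q_i)g\rangle_\pi.
\]
\end{lem}

\begin{proof}
Realize $Q_i$ by a random map $\phi_i$ of $S^V$ that reads and changes only the spins in $B(v_i,\rho)$. Take these maps independent of each other and of $\xi\sim\pi$, and set
\[
 X=\phi_m\circ\dots\circ\phi_1(\xi),\qquad X'=\phi_m\circ\dots\circ\phi_1\circ\phi_0(\xi).
\]
Given $\xi$ and $\phi_0$, the numbers $h(\xi)$ and $h(\phi_0(\xi))$ are the conditional $L^2$ norms of $g(X)$ and $g(X')$. The triangle inequality gives
\[
 \mathcal{D}_{Q_0}(h)\le\E\left(g(X)-g(X')\right)^2.
\]

If $i\in\mathcal{C}$, $j\notin\mathcal{C}$ and $i<j$, then the two balls are disjoint, so $\phi_i$ and $\phi_j$ commute. We may therefore apply all the maps outside the cone first. Call the result $Z$. It has law $\pi$ and is independent of $(\phi_i)_{i\in\mathcal{C}}$. Further, $X'$ is obtained from $Z$ by applying the maps indexed by $\mathcal{C}$ in increasing order, and $X$ by applying those indexed by $\mathcal{C}\setminus\{0\}$. By Lemma \ref{l-union},
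\[
 \E\left(g(X')-g(Z)\right)^2=2\Big\langle g,\Big(I-\prod_{i\in\mathcal{C}}Q_i\Big)g\Big\rangle_\pi
 \le4\sum_{i\in\mathcal{C}}\langle g,(I-Q_i)g\rangle_\pi,
\]
where the product is taken in increasing order. The same bound holds with $X$ in place of $X'$, and $(a-b)^2\le2a^2+2b^2$ finishes the proof.
\end{proof}

\subsection{Random updates}

Set
\[
 \widetilde K_v=\frac{15}{16}I+\frac1{16}K_v,\qquad P=\frac1N\sum_{v\in V}\widetilde K_v.
\]
Each $\widetilde K_v$ is positive semidefinite and local at $v$, and $\langle g,(I-\widetilde K_v)g\rangle_\pi=\cE_v(g)/16$. The nonzero entries of $P$ are at least $p/(16N)$.

\begin{prop}\label{p-energy}
Let $\tau>0$, $D=\mathsf{V}(2\rho)$ and $\kappa=2+\tau\mathsf{V}(15\rho D\tau)$. For $0\le m\le N\tau$ and $f=g^2$,
\[
 \mathcal{D}_P\big(\sqrt{P^mf}\big)\le\frac\kappa N\,\cE(g).
\]
\end{prop}

\begin{proof}
Let $v_0,\dots,v_m$ be independent and uniform on $V$, and let $Q_i=\widetilde K_{v_i}$. Then $P^mf=\E[Q_1\cdots Q_mf]$, the matrix $Q_0$ is independent of $Q_1\cdots Q_m$, and $\E Q_0=P$. As $(a,b)\mapsto(\sqrt a-\sqrt b)^2$ is convex, Jensen's inequality and Lemma \ref{l-cone} give
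\[
 \mathcal{D}_P\big(\sqrt{P^mf}\big)\le\E\,\mathcal{D}_{Q_0}\big(\sqrt{Q_1\cdots Q_mf}\big)
 \le\sum_{v\in V}\cE_v(g)\,\E\,|\{i\in\mathcal{C}\,|\,v_i=v\}|.
\]
It remains to show that the last expectation is at most $\kappa/N$.

The index $0$ contributes $1/N$. Any other index in $\mathcal{C}$ ends a sequence $0=i_0<\dots<i_k$ in which consecutive sites are at distance at most $2\rho$. For a given $k$, the expected number of such sequences with $v_{i_k}=v$ is at most
\[
 \binom mk\frac1N\Big(\frac DN\Big)^k\le\frac1N\Big(\frac{eD\tau}k\Big)^k.
\]
The sum of these bounds over $k>e^2D\tau$ is at most $N^{-1}\sum_{k\ge1}e^{-k}\le1/N$. If instead $k\le e^2D\tau$, then $v_0\in B(v,15\rho D\tau)$. The expected number of $i\ge1$ such that $v_i=v$ and $v_0$ lies in this ball is at most $(m/N)\mathsf{V}(15\rho D\tau)/N$. Adding the three contributions gives $\kappa/N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-ls}(1)]
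Set $M=\lceil16NT_{\TV}\rceil$, so that $M\le N\tau$, and let $t=M/(16N)\ge T_{\TV}$. The matrices $P^M$ and $H_t$ are mixtures of the powers of $N^{-1}\sum_vK_v$, with the laws of $\mathrm{Bin}(M,1/16)$ and $\mathrm{Poi}(M/16)$ as the respective weights. By Lemma \ref{l-known}(3),
\[
 \max_x\|P^M(x,\cdot)-\pi\|_{\TV}\le\frac18+\frac1{16}\le\frac14.
\]
Let $f=g^2$. As $P$ is reversible, Lemma \ref{l-known}(2) gives $\Ent_\pi(P^Mf)\le\frac12\Ent_\pi(f)$. By Lemma \ref{l-step} and Proposition \ref{p-energy},
\[
 \frac12\Ent_\pi(f)\le\sum_{m=0}^{M-1}\left(\Ent_\pi(P^mf)-\Ent_\pi(P^{m+1}f)\right)
 \le\Big(2+\log\frac{16N}p\Big)\frac{M\kappa}N\,\cE(g).
\]
Since $M/N\le\tau$, the assertion follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c-robust}]
The first bound follows from Theorem \ref{t-ls}(1) and the growth assumption. The inverse logarithmic Sobolev constant of $\cE'$ is at most $bT_{\LS}$, so the second bound follows from Lemma \ref{l-known}(4).
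\end{proof}

\subsection{Prescribed updates}

\begin{proof}[Proof of Theorem \ref{t-ls}(2)]
The adjoint $Q^*$ of $Q$ in $L^2(\pi)$ is the same product in reverse order. It is again a circuit of depth $T$, say $Q^*=K_{w_1}\cdots K_{w_M}$. Let $f=g^2$ and $f_i=K_{w_{i+1}}\cdots K_{w_M}f$, so that $f_M=f$ and $f_0=Q^*f$. By Lemma \ref{l-known}(2), $\Ent_\pi(f_0)\le\frac12\Ent_\pi(f)$. Let $\mathcal{C}_i$ be the cone of $i$ in the sequence $K_{w_i},\dots,K_{w_M}$. Lemmas \ref{l-step} and \ref{l-cone} give
\begin{equation}\label{eq-circuit}
 \Ent_\pi(f_i)-\Ent_\pi(f_{i-1})\le16\Big(2+\log\frac1p\Big)\sum_{j\in\mathcal{C}_i}\cE_{w_j}(g).
\end{equation}

Balls in the same layer are disjoint. Hence, if $j\in\mathcal{C}_i$ and $j\ne i$, then $i$ lies in a strictly earlier layer than $j$ and $w_i\in B(w_j,2\rho T)$. A site occurs at most once in each layer. An index $j$ in layer $l$ therefore belongs to at most $1+(l-1)\mathsf{V}(2\rho T)$ cones.

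Let $\mathsf{V}=\mathsf{V}(2\rho T)$. If $\mathsf{V}\ge2$, then $\sum_{l=1}^T(1+(l-1)\mathsf{V})\le T^2\mathsf{V}/2$. Summing (\ref{eq-circuit}) over $i$ then gives
\[
 \frac12\Ent_\pi(f)\le8\Big(2+\log\frac1p\Big)T^2\,\mathsf{V}\,\cE(g),
\]
which is the assertion.

If $\mathsf{V}=1$, the graph has no edges and the cone of $i$ consists of the updates of the site $w_i$ from index $i$ on. The matrices $K_v$ at different sites commute. By the convexity used in Proposition \ref{p-energy}, the updates at the other sites do not increase $\mathcal{D}_{K_{w_i}}(\sqrt{\,\cdot\,})$. The same is true of the updates at $w_i$: if $(x,y)$ has law $\pi(x)K_{w_i}(x,y)$, then this convexity and Lemma \ref{l-union}, applied to the at most $T-1$ later updates at $w_i$ and with the same random maps as in Lemma \ref{l-cone}, give the bound of that lemma with $8\,(|\mathcal{C}_i|+|\mathcal{C}_i|-1)$ in place of $16|\mathcal{C}_i|$. Since $\sum_{l=1}^T(2l-1)=T^2$, the last display holds in this case as well.
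\end{proof}

\begin{rem}
The exponent $d+2$ in Corollary \ref{c-robust} cannot be replaced by a number smaller than $d$. For the East-like process in a box of side $n$, with a fixed density and a single unconstrained corner, $T_{\TV}=O(n)$ by \cite{CFM15}. The configuration in which all other sites are blocked has probability $e^{-cn^d}$ for some $c>0$ and is left at a bounded rate. Testing with its indicator shows that $T_{\LS}$ is at least of order $n^d$.
\end{rem}

\section{Examples}\label{s-ex}

In this section, we verify the hypotheses of Theorem \ref{t-main} for two models in their coexistence regimes and then exhibit exceptional scales.

\subsection{The planar Ising model at low temperatures}

Fix $\beta>\beta_c$ and let $m_*$ be the magnetization in the plus state $\pi$. For the box $\Lambda_\ell$ with plus boundary condition, let $m_\ell$ be the magnetization at the origin and $\theta_\ell$ the total variation mixing time at level $1/4$. We use two known facts: there are $C,c>0$, depending on $\beta$, such that
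\begin{equation}\label{eq-ising}
 0\le m_\ell-m_*\le Ce^{-c\ell},\qquad \theta_\ell\le\ell^{\,C\log\ell},\qquad\forall\ell\ge2.
\end{equation}
The first is a standard consequence of planar duality and of the exponential decay of subcritical connectivities in the random-cluster representation; see \cite{CCS87,G06}. The second is the theorem of Lubetzky, Martinelli, Sly and Toninelli \cite{LMST13}.

\begin{proof}[Proof of Corollary \ref{c-ex}(1)]
Since $m_*<1$, we have $d_0(0)>0$. Let $X$ start from the all-plus configuration, let $Y$ be stationary with law $\pi$, and let $X^\ell$ start from the all-plus configuration with the spins outside $\Lambda_\ell$ frozen. Under the monotone coupling, $Y_t\le X_t\le X^\ell_t$. The distance to equilibrium of $X^\ell$ at time $k\theta_\ell$ is at most $2^{-k}$. By translation invariance and (\ref{eq-ising}),
\[
 d_n(t)\le|\Lambda_n|\,\frac{\E X^\ell_t(0)-m_*}2\le|\Lambda_n|\left(Ce^{-c\ell}+2^{-\lfloor t/\theta_\ell\rfloor}\right).
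\]
With $\ell=\lceil3c^{-1}\log n\rceil$, the right side tends to $0$ uniformly for $t\ge5\theta_\ell\log n$. Hence, for every $\epsilon$,
\[
 \oT_n(\epsilon)\le\exp\{O((\log\log n)^2)\},
\]
and Theorem \ref{t-main}(1) applies.
\end{proof}

By Remark \ref{r-count}, only $O((\log J)^2)$ of the first $J$ scales are exceptional in this example.

\subsection{The supercritical contact process}

This chain is not reversible and has more than one invariant measure.

\begin{proof}[Proof of Corollary \ref{c-ex}(2)]
The flip rates are at most $1+2d\lambda$, so a linear change of time gives a local chain. Clearly $d_0(0)>0$. Let $X$ start from the fully occupied configuration and let $Y\le X$ be stationary with law $\pi$. Let $\zeta$ be the extinction time of the process started from a single site. By self-duality and \cite[Part I, Theorem 2.30]{Li99}, there are $C,c>0$ such that
\[
 \mathbb{P}(X_t(0)\ne Y_t(0))=\mathbb{P}(t<\zeta<\infty)\le Ce^{-ct}.
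\]
Thus $d_n(t)\le C|\Lambda_n|e^{-ct}$ and $\oT_n(\epsilon)=O(\log n)$. Parts (1) and (2) of Theorem \ref{t-main} apply.
\end{proof}

\subsection{A product chain with exceptional scales}\label{ss-sharp}

As in Lacoin's example \cite{L15}, the obstruction comes from rare coordinates that are slow.

\begin{proof}[Proof of Proposition \ref{p-sharp}]
Let $S=\{0,1,2,\dots\}$. When its clock rings, a positive spin decreases by one, and a zero spin stays. Let $\pi$ be the point mass at the zero configuration. Set $\ell_k=4^k$. Under $\nu$, let each spin equal $\ell_k$ with probability $e^{-\ell_k/20}$ for $k\ge3$, and equal $0$ otherwise. Then
\[
 d_n(t)=1-(1-q(t))^{|\Lambda_n|},\qquad
 q(t)=\sum_{k\ge3}e^{-\ell_k/20}\,\mathbb{P}(\mathrm{Poi}(t)<\ell_k).
\]
Recall that $\mathbb{P}(\mathrm{Poi}(t)\le t/2)\le e^{-\gamma t}$, where $\gamma=(1-\log2)/2>1/10$. Splitting the sum at $\ell_k=t/2$ gives $q(t)=O(e^{-t/40})$. Hence (\ref{eq-ass}) holds and $t_n=O(\log n)$.

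Now let $t\in[\ell_k/2,3\ell_k/4]$ and $k\ra\infty$. The $k$th term of $q(t)$ is $(1-o(1))e^{-\ell_k/20}$, and the later terms add up to $O(e^{-\ell_k/5})$. As $\ell_{k-1}=\ell_k/4$, the earlier terms add up to at most $e^{-\gamma\ell_k/2}=o(e^{-\ell_k/20})$. Choose $n_k$ with $|\Lambda_{n_k}|\sim e^{\ell_k/20}$. Then $d_{n_k}(t)\ra1-e^{-1}\in(1/4,3/4)$, uniformly on this interval. For large $k$, we obtain
\[
 \uT_{n_k}(1/4)\le\frac{\ell_k}2,\qquad\oT_{n_k}(1/4)\ge\frac{3\ell_k}4,
\]
so there is no cutoff along $\mathbb{N}$.
\end{proof}

Here $\log n_k$ is of order $4^k$, so the number of exceptional scales $j\le J$ is of order $\log J$.

\appendix
\section{Auxiliary results}

The first lemma lists the published facts used in Section \ref{s-finite}.

\begin{lem}\label{l-known}
\leavevmode
\begin{itemize}
\item[(1)] If $\mu$ is a probability with finite support whose nonzero masses are at least $q$, then $\Ent_\mu(h^2)\le(2+\log(1/q))\operatorname{Var}_\mu(h)$ for all $h$.
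\item[(2)] If $\pi Q=\pi$ and $\max_x\|Q(x,\cdot)-\pi\|_{\TV}\le1/4$, then $\Ent_\pi(Q^*f)\le\frac12\Ent_\pi(f)$ for all $f\ge0$, where $Q^*$ is the adjoint in $L^2(\pi)$.
\item[(3)] The laws of $\mathrm{Bin}(M,\delta)$ and $\mathrm{Poi}(M\delta)$ are within $\delta$ in the total variation.
\item[(4)] The uniform mixing time of a finite reversible chain in continuous time is at most $CT_{\LS}\log(e+\log(1/\pi_*))$, where $C$ is universal.
\end{itemize}
\end{lem}

\begin{proof}
By \cite[Theorem A.1]{DSC96}, the best constant in (1) is $\frac{u+1}{u-1}\log u$, where $1/(u+1)$ is the smallest nonzero mass, and it equals $2$ when $u=1$. This is at most $2+\log u$. Part (2) holds because the contraction coefficient of the relative entropy is at most $\max_{x,y}\|Q(x,\cdot)-Q(y,\cdot)\|_{\TV}$; see \cite{CIR93}. Part (3) is in \cite{BH84} and part (4) is \cite[Corollary 3.8]{DSC96}.
\end{proof}

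The next lemma is a version of Gao's union bound for sequences of projections \cite{Gao15}.

\begin{lem}\label{l-union}
Let $Q_1,\dots,Q_k$ be self-adjoint operators on a real Hilbert space with $0\le Q_i\le I$. Then, for every $g$,
\[
 \langle g,(I-Q_1\cdots Q_k)g\rangle\le2\sum_{i=1}^k\langle g,(I-Q_i)g\rangle.
\]
\end{lem}

\begin{proof}
Set $g_0=g$ and $g_i=Q_ig_{i-1}$. By self-adjointness, the left side is $a:=\langle g,g-g_k\rangle\ge0$. Let $E$ be the sum on the right side. Since $I-Q_i\le I-Q_i^2$,
\[
 \sum_{i=1}^k\langle g_{i-1},(I-Q_i)g_{i-1}\rangle\le\|g\|^2-\|g_k\|^2=2a-\|g-g_k\|^2\le2a.
\]
The Cauchy--Schwarz inequality for the nonnegative forms $I-Q_i$ gives
\[
 a=\sum_{i=1}^k\langle g,(I-Q_i)g_{i-1}\rangle\le\sqrt{2aE}.
\]
Hence $a\le2E$.
\end{proof}

\begin{lem}\label{l-density}
Let $b_j\ge0$ satisfy $\sum_{j=1}^Jb_j=o(J)$. There is a set $\mathcal{J}\subset\mathbb{N}$ of density one along which $b_{j+i}\ra0$ for every $i\in\Z$.
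\end{lem}

\begin{proof}
Put $b_j=0$ for $j\le0$ and $c_j=\sum_{i\in\Z}2^{-|i|}\min\{1,b_{j+i}\}$. By dominated convergence, $a_J:=J^{-1}\sum_{j=1}^Jc_j\ra0$. Let $\delta_j=\sup_{J\ge j}\sqrt{a_J}+1/j$, which decreases to $0$, and set $\mathcal{J}=\{j\,|\,c_j\le\delta_j\}$. The number of $j\le J$ outside $\mathcal{J}$ is at most $Ja_J/\delta_J\le J\sqrt{a_J}=o(J)$. Along $\mathcal{J}$ we have $c_j\ra0$, which gives the assertion.
\end{proof}

\end{document}
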